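\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\EC}{\widehat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\Rat}{\textup{Rat}}
\newcommand{\PSL}{\textup{PSL}_2(\mathbb{C})}
\newcommand{\id}{\textup{id}}
\newcommand{\ii}{\textup{i}}
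\newcommand{\Cut}{\textup{Cut}}
\newcommand{\Glue}{\textup{Glue}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{The topology of spaces of rational maps with Herman rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a degree, finitely many periods and as many Brjuno rotation numbers. We show that the rational maps with marked cycles of Herman rings having these data form a complex manifold with the homotopy type of a finite complex. For invariant rings whose rotation numbers are distinct up to sign, we classify the connected components by weighted trees and compute the homotopy type of each of them. In particular, the moduli space of maps of degree $d$ with one marked invariant Herman ring of given Brjuno rotation number has exactly $d-2$ components, each homotopy equivalent to a product of two spaces of based rational maps.
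\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A cycle of Siegel disks with a Brjuno rotation number is detected by the multiplier of a periodic orbit. The rational maps with such a cycle therefore form an algebraic variety, whose topology is of finite type for general reasons. A Herman ring contains no periodic point, and there is no multiplier to use. Ma\~n\'e \cite{Man85} proved that a Herman ring can always be destroyed by a small perturbation. So one may ask what kind of space the maps with Herman rings form, and in particular when two of them can be deformed into each other without losing the rings. The behavior of Herman rings in parameter space is among the open topics in the recent survey \cite{CGN25}.

Shishikura \cite{Shi87} related Herman rings to Siegel disks by surgery and proved that a map of degree $d$ has at most $d-2$ cycles of them. In \cite{Shi89} he described their configurations by trees. Risler \cite{Ris99} proved that a ring with Brjuno rotation number persists locally on a complex hypersurface; see \cite{GY22} for a proof by renormalization. Global results concern special families. Fagella and Geyer \cite{FG03} treated the standard family, and Buff, Fagella, Geyer and Henriksen \cite{BFGH05} studied the Arnold disks in the family $\lambda z^2(az+1)/(z+a)$. Yang \cite{Yan20} found one-parameter families of cubic maps with rings of any period. Lim \cite{Lim23} studied the degeneration of bounded type rings whose boundaries contain all the free critical points. Among hyperbolic maps, the components with Cantor sets of circles as Julia sets were described by Wang and Yin \cite{WY16}. In the full space $\Rat_d$ of rational maps of degree $d$, to our knowledge, even the finiteness of the number of components of a Herman ring locus has not been proved. We study these loci with no hypothesis on the critical orbits.

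Let $\T=\R/\Z$ and $\rho_\theta(w)=w+\theta$. An irrational $\theta$ is a {\em Brjuno number} if the denominators of its convergents satisfy $\sum q_n^{-1}\log q_{n+1}<\infty$. Throughout the paper we fix integers $d\ge3$, $k\ge1$, $p_1,\dots,p_k\ge1$ and Brjuno numbers $\theta_1,\dots,\theta_k\in\T$.

\begin{defi}
Let $\cH$ be the set of all $x=(f,h_1,\dots,h_k)$, where $f\in\Rat_d$ and $h_i$ is an embedding of $\T$ into a Herman ring $A_i$ of $f$ of exact period $p_i$, such that
\begin{equation}\label{conj}
f^{p_i}\circ h_i=h_i\circ\rho_{\theta_i}
\end{equation}
and $A_1,\dots,A_k$ belong to distinct cycles. We give $\cH$ the topology of uniform convergence of $f$ and the $h_i$.
\end{defi}

The map $h_i$ parametrizes an invariant curve by its conformal angle. It is determined by $h_i(0)$, so choosing it amounts to marking a point of $A_i$. The group $\PSL$ acts freely on $\cH$ by conjugation.

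Suppose that all $p_i$ equal $1$. Then $x$ has a tree $T(x)$ whose vertices are the components of $\EC\setminus\bigcup h_i(\T)$ and whose edges $1,\dots,k$ are the curves. The {\em inner} end of the edge $i$ is the component on the left of $h_i$, and the other end is {\em outer}. The {\em weight} $n_v$ of a vertex $v$ is the number of fixed points in it, counted with multiplicity, and $\kappa_v$ is its valence. By a {\em weighted tree} we mean the isomorphism class of a tree with $k$ labeled oriented edges and nonnegative integer weights of sum $d+1$. It is {\em admissible} if $n_v\ge1$ at every vertex and $n_v\ge2$ at every leaf.

For $n,\kappa\ge1$, let $V(n,\kappa)$ be the affine variety of all $(P,Q,a_1,\dots,a_{\kappa-1})$, where $P$ and $Q$ are coprime monic polynomials of degrees $n-1$ and $n$, and the $a_j\in\C$ are distinct points with $Q(a_j)\ne0$.

\begin{mainthm}
For all periods and all Brjuno rotation numbers,
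\begin{enumerate}[label=\textup{(\alph*)}]
\item $\cH$ is a complex manifold of dimension $2d+1$, possibly empty;
\item $\cH$ has the homotopy type of a finite simplicial complex. In particular, it has finitely many connected components.
\end{enumerate}
If all $p_i$ equal $1$ and $\theta_i\ne\pm\theta_j$ for $i\ne j$, then moreover
\begin{enumerate}[label=\textup{(\alph*)},start=3]
\item $x\mapsto T(x)$ induces a bijection from the connected components of $\cH$ to the admissible weighted trees;
\item the quotient by $\PSL$ of the component with tree $T$ is homotopy equivalent to $\T^{k-1}\times\prod_{v}V(n_v,\kappa_v)$.
\end{enumerate}
\end{mainthm}

Let $\Rat_n^*$ be the space of rational maps of degree $n$ vanishing at $\infty$. It is connected, its fundamental group is $\Z$ (see \cite{Seg79}), and it has the homology of the braid group on $2n$ strands \cite{CCMM91}.

\begin{cor}\label{maincor}
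Assume the hypotheses of Parts \textup{(c)} and \textup{(d)}. If $k=1$, then $\cH/\PSL$ has exactly $d-2$ components, homotopy equivalent to $\Rat_a^*\times\Rat_{d-1-a}^*$ for $1\le a\le d-2$. If $k=d-2$, then it has exactly $2^{d-3}(d-2)!$ components, each homotopy equivalent to the torus $\T^{2d-4}$.
\end{cor}

\begin{rmk}
Part (a) combines Risler's theorem with a transversality argument; the global statements (b)--(d) are the main content. For rings of higher period, or when $\theta_i=\pm\theta_j$, we prove finiteness but do not list the components. Part (c) does fail without its hypothesis on the rotation numbers. Take $d=4$, $\theta_1=\theta_2$ and a consistently oriented path with weights $2,1,2$. The surgery of \cite{Shi87} would turn the middle vertex into a quadratic map with fixed point multipliers $\lambda\ne1$ and $1/\lambda$, which the holomorphic index formula forbids.
\end{rmk}

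\section{The parameter space $\cH$ and its local structure}

In this section, we recall Risler's theorem and use it to construct charts on $\cH$.

\subsection{Perturbations of rotations}
Let $\Pi_r=\{w\in\C/\Z:|\im w|<r\}$, and let $B_r$ be the Banach space of bounded holomorphic functions on $\Pi_r$, with sup norm $\|\cdot\|_r$. Identities between maps close to $\id$ or to $\rho_\theta$ are read as identities between their lifts to $\C$.

\begin{thm}[{\cite[Theorem 4]{Ris99}; see also \cite[Theorem 5.2]{MS03}}]\label{risler}
Let $\theta$ be a Brjuno number and $r>r'>0$. On a neighborhood of $0$ in $B_r$ there are holomorphic maps $u\mapsto\ell(u)\in\C$ and $u\mapsto\xi_u\in B_{r'}$, vanishing at $0$, such that $\Phi_u=\id+\xi_u$ satisfies
\[
(\rho_\theta+u)\circ\Phi_u=\Phi_u\circ\rho_\theta+\ell(u)\quad\text{on }\Pi_{r'}.
\]
\end{thm}

Integrating this equation over $\T$ gives
\begin{equation}\label{mean}
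\ell(u)=\int_\T u\circ\Phi_u\,dw.
\end{equation}
In particular, the differential of $\ell$ at $0$ is $u\mapsto\int_\T u\,dw$. The next lemma shows that Theorem \ref{risler} accounts for all nearby invariant curves.

\begin{lem}\label{unique}
Let $\theta$ be irrational, $0<\delta\le1/10$, and $\Phi=\id+\xi$ with $\|\xi\|_{4\delta}\le\delta/4$. Suppose that $F\circ\Phi=\Phi\circ\rho_\theta+b$ on $\Pi_{4\delta}$ for some $b\in\C$. If $\eta:\T\to\C/\Z$ is continuous, $|\eta-\id|\le\delta$ and $F\circ\eta=\eta\circ\rho_\theta$, then $b=0$ and $\eta=\Phi(\cdot+t)$ for a constant $t$ with $|t|\le\sup|\eta-\id|+\|\xi\|_{4\delta}$.
\end{lem}

\begin{proof}
Cauchy's estimate gives $|\xi'|\le1/8$ on $\overline{\Pi}_{2\delta}$. By the contraction principle, there is a continuous $\sigma:\T\to\C$ with $\eta(w)=\Phi(w+\sigma(w))$, and $|\sigma|$ obeys the bound stated for $|t|$. The two functional equations give
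\[
b=\Phi(w+\theta+\sigma(w+\theta))-\Phi(w+\theta+\sigma(w))=a(w)\big(\sigma(w+\theta)-\sigma(w)\big),
\]
where $a(w)$ is an average of $\Phi'$, so $|a(w)-1|\le1/8$. Dividing by $a$ and integrating, we obtain $b\int_\T dw/a=0$. Since $\re(1/a)>0$, we have $b=0$. Then $\sigma$ is invariant under $\rho_\theta$, hence constant.
\end{proof}

\begin{lem}\label{wide}
Let $\theta$ be a Brjuno number, $r_n\to\infty$ and $\|u_n\|_{r_n}\le1/10$. Let $\eta_n:\T\to\C/\Z$ be continuous, with $|\eta_n-\id|\le1/10$ and $(\rho_\theta+u_n)\circ\eta_n=\eta_n\circ\rho_\theta$. Then for each $r>0$, $\eta_n$ extends univalently to $\Pi_r$ when $n$ is large.
\end{lem}

\begin{proof}
The $m$-th Fourier coefficient of $u_n$ is at most $e^{-2\pi|m|r_n}$ in modulus. So $u_n-\int_\T u_n$ tends to $0$ in $B_{r+2}$. Applying Theorem \ref{risler} to this function, we get maps $\Phi_n\to\id$ on $\Pi_{r+1}$ and constants $b_n$ with $(\rho_\theta+u_n)\circ\Phi_n=\Phi_n\circ\rho_\theta+b_n$. For large $n$, $\Phi_n$ is univalent on $\Pi_{r+1/2}$, and Lemma \ref{unique} gives $\eta_n=\Phi_n(\cdot+t_n)$ with $|t_n|\le1/8$.
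\end{proof}

\subsection{Invariant curves in Herman rings}
Let $x\in\cH$. In a linearizing coordinate of $A_i$, the map $h_i$ has the form $w\mapsto\pm w+c$. So it extends univalently to some $\Pi_r$. Every such extension satisfies \eqref{conj} and has its image in $A_i$. We define the {\em width} of $x$ by
\[
W(x)=\sup\{r:\text{every }h_i\text{ extends univalently to }\Pi_r\},
\]
and put $\cH_r=\{x\in\cH:W(x)>r\}$. We write $h_{ij}=f^j\circ h_i$, and denote by $\Gamma$ the union of the curves $h_{ij}(\T)$ for $1\le i\le k$ and $0\le j<p_i$. Let $p=p_1\cdots p_k$.

\begin{lem}\label{recognize}
Let $f\in\Rat_d$, and let $h_1,\dots,h_k$ be univalent near $\T$ and satisfy \eqref{conj}. Then $(f,h_1,\dots,h_k)\in\cH$ if and only if the curves forming $\Gamma$ are pairwise disjoint and every component of $\EC\setminus\Gamma$ meets the Julia set $J(f)$.

If the curves are disjoint, then a component misses $J(f)$ if and only if it misses $f^{-p}(\Gamma)$. Such a component is a disk or an annulus bounded by invariant curves of a single rotation domain.
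\end{lem}

\begin{proof}
By the classification of periodic Fatou components, each $h_{ij}(\T)$ is an invariant curve of a Siegel disk or a Herman ring. The tuple lies in $\cH$ exactly when the curves lie in distinct Herman rings. In that case every component of $\EC\setminus\Gamma$ contains a boundary component of a ring, and so meets $J(f)$. Otherwise, if the curves are disjoint, one of them bounds a disk or two of them bound an annulus inside a rotation domain. This disk or annulus contains a component of $\EC\setminus\Gamma$.

If a component $U$ misses $J(f)$, then $\overline U$ lies in one rotation domain. So $U$ has the stated form and $f^p(U)=U$. Conversely, suppose that $U$ misses $f^{-p}(\Gamma)$. Since $f^p$ locally preserves the two sides of each curve, $f^p(U)$ meets $U$. Hence $f^p(U)\subset U$, and $U$ misses $J(f)$ by Montel's theorem.
\end{proof}

\subsection{Charts on $\cH$}

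\begin{prop}\label{local}
The space $\cH$ is a complex manifold of dimension $2d+1$. Each $\cH_r$ is open, and the extensions of the $h_i$ to $\Pi_r$ depend continuously on $x\in\cH_r$.
\end{prop}

\begin{proof}
The proof has two steps.

\medskip
{\bf Step 1.} We find local equations for $\cH$.

Fix $x=(f,h_1,\dots,h_k)$ and $0<r<r'<r''<W(x)$. For $g\in\Rat_d$ near $f$, put
\[
u_i(g)=h_i^{-1}\circ g^{p_i}\circ h_i-\rho_{\theta_i}\in B_{r''},\qquad L_i(g)=\ell(u_i(g)),
\]
using Theorem \ref{risler} for $\theta_i$ and the widths $r''>r'$. The map $L=(L_1,\dots,L_k)$ is holomorphic. If $L(g)=0$ and $t\in\C^k$ is small, then the maps
\[
h_i\circ\Phi_{u_i(g)}(\cdot+t_i)
\]
satisfy \eqref{conj} for $g$. They are univalent and close to $h_i$ on a neighborhood of $\overline\Pi_r$. Each component of $\EC\setminus\Gamma$ contains a repelling periodic point of $f$, which persists for $g$. So by Lemma \ref{recognize} we have obtained a point of $\cH_r$. By Lemma \ref{unique}, every point of $\cH$ near $x$ has this form, with $t$ small and depending continuously on the point. Thus $(g,t)$ identifies a neighborhood of $x$ with a neighborhood of $(f,0)$ in $L^{-1}(0)\times\C^k$. This proves the second assertion.

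\medskip
{\bf Step 2.} We show that $L$ is a submersion at $f$. The argument is of the kind used in \cite{Man85} and \cite{Eps99}.

A tangent vector to $\Rat_d$ at $f$ is a holomorphic section $\dot f$ of $f^*T\EC$. We choose the coordinate so that $\infty\notin\Gamma$. By \eqref{mean} and the chain rule,
\[
dL_i(\dot f)=\sum_{j=0}^{p_i-1}\int_\T\frac{\dot f\circ h_{ij}}{h'_{i,j+1}}\,dw.
\]
Suppose that $\sum a_i\,dL_i=0$. For a continuous vector field $X$ on $\EC$, define
\[
\Lambda(X)=\sum_i a_i\sum_{j=0}^{p_i-1}\int_\T\frac{X\circ h_{ij}}{h_{ij}'}\,dw.
\]
Since $h_{i,p_i}=h_i\circ\rho_{\theta_i}$, we have $\Lambda(X)=\Lambda(Y)$ whenever $X\circ f-f'Y$ is a holomorphic section. Taking $Y=0$ shows that $\Lambda$ vanishes on holomorphic vector fields. So for a bounded Beltrami differential $\mu$ we may put $\Lambda[\mu]=\Lambda(X)$, where $\bar\partial X=\mu$. Taking $\bar\partial Y=f^*\mu$ gives $\Lambda[\mu]=\Lambda[f^*\mu]$.

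If $\mu$ has compact support in $\C\setminus\Gamma$, we can take for $X$ its Cauchy transform. Then $\Lambda[\mu]=\iint\mu q$, where
\[
q(\zeta)=\frac1\pi\sum_i a_i\sum_{j=0}^{p_i-1}\int_\T\frac{dw}{h_{ij}'(w)\,(h_{ij}(w)-\zeta)}.
\]
This Cauchy integral is holomorphic off $\Gamma$. Its jump across $h_{ij}(\T)$ is a nonzero constant times $a_i/(h_{ij}')^2$.

Let $U$ be a strictly preperiodic Fatou component, and let $\mu$ have compact support in $U\cap\C$. The sets $f^{-n}(U)$ are pairwise disjoint. So $\nu=\sum_{n\ge0}(f^n)^*\mu$ is bounded, and $\Lambda[\mu]=\Lambda[\nu]-\Lambda[f^*\nu]=0$. Hence $q=0$ on $U$. Such components exist, because $f$ is injective on a cycle of Herman rings. Their preimages accumulate at every point of $J(f)$, so they meet every component of $\EC\setminus\Gamma$. It follows that $q\equiv0$ and that all $a_i$ vanish.

Therefore $L^{-1}(0)\times\C^k$ is a complex manifold of dimension $2d+1$ near $(f,0)$. The charts are compatible, since the injective map $x\mapsto(f,h_1(0),\dots,h_k(0))$ is a holomorphic immersion in each of them.
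\end{proof}

\section{Stretching the Herman rings}

In this section, we show that the topology of $\cH$ is carried by the maps of large width, and then we describe these maps near their rings.

\subsection{Damped stretching}
A single map can be made wide by stretching its rings and pulling the Beltrami differential back by the dynamics; compare \cite{BH88, FG03, BFGH05}. This is not enough for families. When the map varies, the pulled back differentials need not converge at the points that never enter the rings of the limit map. We therefore damp the $n$-th pullback by a factor $\beta^n$. The result is continuous but only almost invariant, and we remove the error by a retraction.

\begin{prop}\label{stretch}
For every $r>0$, the inclusion $\cH_r\subset\cH$ is a weak homotopy equivalence.
\end{prop}

\begin{proof}
Let $K\subset\cH$ and $K'\subset K\cap\cH_r$ be compact, and put $C=(K'\times[0,1])\cup(K\times\{1\})$. It suffices to find a homotopy $K\times[0,1]\to\cH$ that starts with the inclusion and maps $C$ into $\cH_r$. We construct it in three steps.

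\medskip
{\bf Step 1.} We define homotopies with values in the metric space $\mathcal M=\Rat_d\times C^0(\T,\EC)^k$.

Since $W$ is lower semicontinuous, there are $r_0>0$ and $r_1>r$ with $K\subset\cH_{r_0}$ and $K'\subset\cH_{r_1}$. Choose a smooth even function $b\ge0$ with compact support in $(-r_0,r_0)$ and $\int_0^{r_0}b=r$. For $0\le t\le1$, let
\[
a_t(y)=y+t\int_0^yb,\qquad\psi_t(w)=\re w+\ii\,a_t(\im w).
\]
The Beltrami coefficient $\mu_t$ of $\psi_t$ is continuous, compactly supported in $\Pi_{r_0}$, and invariant under real translations.

For $x\in K$, let $\nu^0$ equal $(h_{ij})_*\mu_t$ on each $h_{ij}(\Pi_{r_0})$ and $0$ elsewhere. For $0<\beta<1$, put
\[
\nu=(1-\beta)\sum_{n\ge0}\beta^n(f^n)^*\nu^0.
\]
Then $\|\nu\|_\infty\le\|\mu_1\|_\infty<1$. On the marked cycles of rings, $\nu^0$ is invariant, so $\nu=\nu^0$ there. From $\nu=(1-\beta)\nu^0+\beta f^*\nu$ we get
\begin{equation}\label{almost}
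\|\nu-f^*\nu\|_\infty\le2(1-\beta).
\end{equation}
Let $\phi$ and $\tilde\phi$ be the quasiconformal homeomorphisms fixing $0,1,\infty$ with Beltrami coefficients $\nu$ and $f^*\nu$. Define
\[
G_\beta(x,t)=(\phi\circ f\circ\tilde\phi^{-1},\ \phi\circ h_1,\dots,\phi\circ h_k)\in\mathcal M.
\]
Clearly $G_\beta(x,0)=x$.

The map $G_\beta$ is continuous. Indeed, let $(x_m,t_m)\to(x,t)$. By Proposition \ref{local}, the differentials $\nu^0$ converge uniformly. So each term of the series for $\nu$ and $f^*\nu$ converges at every point whose $f$-orbit avoids the critical points. The series converge uniformly, so $\nu$ and $f^*\nu$ converge almost everywhere. Hence $\phi$ and $\tilde\phi$ converge uniformly \cite{AB60}.

\medskip
{\bf Step 2.} Let $\beta_m\to1$ and $(x_m,t_m)\in K\times[0,1]$. We show that a subsequence of $G_{\beta_m}(x_m,t_m)$ converges to some $y\in\cH$, and that $y\in\cH_r$ if all $(x_m,t_m)$ lie in $C$.

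Passing to a subsequence, we may assume that $(x_m,t_m)\to(x,t)$ and that $\phi_m$ converges to a quasiconformal map $\phi$. By \eqref{almost}, the maximal dilatation of $\tilde\phi_m\circ\phi_m^{-1}$ tends to $1$. So $\tilde\phi_m\to\phi$ as well, and the limit is
\[
y=(\phi\circ f\circ\phi^{-1},\ \phi\circ h_1,\dots,\phi\circ h_k).
\]
Its first entry is a uniform limit of rational maps and is topologically conjugate to $f$. Thus $y\in\cH$.

Suppose that $x$ and all $x_m$ lie in $\cH_s$. Then $\phi_m\circ h_i^{(m)}\circ\psi_{t_m}^{-1}$ is conformal on $\Pi_{a_{t_m}(s)}$, where $h_i^{(m)}$ belongs to $x_m$. So $\phi\circ h_i\circ\psi_t^{-1}$ is conformal on $\Pi_{a_t(s)}$. It equals $\phi\circ h_i$ on $\T$, whence $W(y)\ge a_t(s)$. If all $x_m$ lie in $K'$, this gives $W(y)\ge a_t(r_1)>r$. If all $t_m$ equal $1$, it gives $W(y)\ge a_1(r_0)>r$. For a sequence in $C$, one of the two cases occurs along a subsequence.

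\medskip
{\bf Step 3.} We project to $\cH$.

By Proposition \ref{local}, $\cH$ is locally compact, so it is closed in an open subset of $\mathcal M$. As a metrizable manifold it is an absolute neighborhood retract \cite{Han51}. So there are an open set $\mathcal N\supset\cH$ in $\mathcal M$ and a retraction $\pi:\mathcal N\to\cH$. The set $\pi^{-1}(\cH_r)$ is open too. By Step 2, for $\beta$ close to $1$ the map $G_\beta$ takes $K\times[0,1]$ into $\mathcal N$ and $C$ into $\pi^{-1}(\cH_r)$. Then $\pi\circ G_\beta$ is the required homotopy.
\end{proof}

\subsection{Wide rings in M\"obius coordinates}
Write $E(w)=e^{2\pi\ii w}$ and $\lambda_i=E(\theta_i)$. For $x\in\cH$, let $M_i(x)$ be the M\"obius map such that $M_i(x)\circ E$ and $h_i$ have the same $2$-jet at $0$. It depends continuously on $x$.

\begin{lem}\label{frames}
Along any sequence with $W(x)\to\infty$, we have $M_i(x)^{-1}\circ h_i\to E$ locally uniformly on $\C/\Z$. Consequently $M_i(x)^{-1}\circ f^{p_i}\circ M_i(x)$ tends to $z\mapsto\lambda_iz$ locally uniformly on $\C^*$, and $M_i(x)$ eventually maps any given compact subset of $\C^*$ into $A_i$.
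\end{lem}

\begin{proof}
The maps $M_i(x)^{-1}\circ h_i\circ E^{-1}$ are univalent on annuli exhausting $\C^*$, and have the $2$-jet of the identity at $1$. By the area theorem, univalent meromorphic functions on a domain with this normalization form a compact family. Any limit is univalent on $\C^*$, hence M\"obius, hence the identity.
\end{proof}

From now on, $\ell$ and $\Phi_u$ refer to Theorem \ref{risler} for the relevant $\theta_i$ and the widths $1>1/2$. We fix $0<\varepsilon_0<1/10$ such that they are defined, with $\|\xi_u\|_{1/2}\le1/40$, whenever $\|u\|_1<\varepsilon_0$. Lemma \ref{unique} then applies with $\delta=1/10$. Given $f$ and a M\"obius map $M_i$, we put
\begin{equation}\label{ui}
F_i=M_i^{-1}\circ f^{p_i}\circ M_i,\qquad u_i(w)=\frac1{2\pi\ii}\log\frac{F_i(E(w))}{\lambda_iE(w)},
\end{equation}
with the principal logarithm, wherever the quotient is close to $1$. Thus $F_i\circ E=E\circ(\rho_{\theta_i}+u_i)$.

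\section{Proof of the Main Theorem}

Part (a) is contained in Proposition \ref{local}. We prove Part (b) in the first subsection, and Parts (c) and (d) in the other three. Both proofs end with the following formal fact, the {\em two-out-of-six property}: if $\alpha_2\circ\alpha_1$ and $\alpha_3\circ\alpha_2$ are weak homotopy equivalences, then so are $\alpha_1$, $\alpha_2$ and $\alpha_3$.

\subsection{Finiteness of the homotopy type}
We call a set {\em definable} if it is definable in the structure $\R_{\rm an}$, that is, globally subanalytic. This class contains the semialgebraic sets, and the graphs over compact semialgebraic sets of functions analytic near them. It is closed under Boolean operations, products and projections. The structure is o-minimal \cite{Dri86}, which has the following consequences.

\begin{thm}[{\cite[Chapters 8 and 9]{Dri98}}]\label{tame}
A definable set has the homotopy type of a finite simplicial complex. For a continuous definable map, the target has a finite definable partition over each piece of which the map is a trivial fibration. The trivializations can be chosen to respect finitely many given definable subsets of the source.
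\end{thm}

For $R\ge e^{4\pi}$, let $\cY_R$ be the set of $x\in\cH$ such that for every $i$, with $M_i=M_i(x)$,
\begin{equation}\label{near}
|F_i(z)/(\lambda_iz)-1|\le\varepsilon_0\quad\text{for }1/R\le|z|\le R,
\end{equation}
and $h_i=M_i\circ E\circ\eta_i$ with $|\eta_i-\id|\le1/10$ on $\T$. These sets decrease as $R$ increases. Note that \eqref{near} implies $|u_i|<\varepsilon_0/2$ on the corresponding strip.

\begin{lem}\label{definable}
There is an embedding of $\cY_{e^{4\pi}}$ into a real algebraic variety under which $\{(x,R):x\in\cY_R\}$ is definable.
\end{lem}

\begin{proof}
By Lemma \ref{unique}, $\ell(u_i)=0$ and $\eta_i=\Phi_{u_i}(\cdot+t_i)$ with $|t_i|\le1/8$. The map
\[
x\mapsto(f,M_1,\dots,M_k,t_1,\dots,t_k)\in\Rat_d\times\PSL^k\times\C^k
\]
is a homeomorphism from $\cY_R$ onto the set of tuples satisfying \eqref{near} and the following conditions:
\begin{enumerate}
\item $\ell(u_i)=0$, $|t_i|\le1/8$, and $|\Phi_{u_i}(w+t_i)-w|\le1/10$ on $\T$;
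\item $\Phi_{u_i}(w+t_i)=w+O(w^3)$ at $w=0$;
\item the curves $h_{ij}(\T)$ defined by $h_i=M_i\circ E\circ\Phi_{u_i}(\cdot+t_i)$ are pairwise disjoint, and every component of $\EC\setminus\Gamma$ meets $f^{-p}(\Gamma)$.
\end{enumerate}
Here (3) comes from Lemma \ref{recognize}. Condition \eqref{near} is semialgebraic in $(f,M_i,R)$. We claim that, on the set where it holds for $R=e^{4\pi}$, the functions $\ell(u_i)$ and $\Phi_{u_i}(w)$ are definable, for $w$ in the rectangle $|\re w|\le2$, $|\im w|\le1/4$.

Write $F_i=P/Q$ in lowest terms, and view $[P:Q]$ as a point of the projective space of pairs of polynomials of degree at most $d^{p_i}$. The maps of degree $d^{p_i}$ satisfying \eqref{near} for $R=e^{4\pi}$ form a semialgebraic subset $Z$ of this space. At a point of the compact set $\overline Z$ we still have $|P-\lambda_izQ|\le\varepsilon_0|zQ|$ on the annulus, so $Q\not\equiv0$. By Hurwitz's theorem, $Q$ has no zero in $e^{-4\pi}<|z|<e^{4\pi}$. Therefore \eqref{ui} defines a holomorphic map from a neighborhood of $\overline Z$ into the ball $\{\|u\|_1<\varepsilon_0\}$. So $\ell(u_i)$ and $\Phi_{u_i}(w)$ are analytic near compact semialgebraic sets. Since $[P:Q]$ depends algebraically on $(f,M_i)$, the claim follows.

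Now (1) and (2) are definable conditions, and $\Gamma$ and $f^{-p}(\Gamma)$ vary in definable families of subsets of $\EC$. By Theorem \ref{tame}, the topological type of $(\EC,\Gamma,f^{-p}(\Gamma))$ is constant on the pieces of a finite definable partition. Hence (3) is definable as well.
\end{proof}

\begin{proof}[Proof of Part \textup{(b)} of the Main Theorem]
By Lemma \ref{definable} and Theorem \ref{tame}, the family $\cY_R$ is trivial over an interval $(R_1,\infty)$. Let $R'>R>R_1$. There is a continuous family of homeomorphisms $\Theta_s:\cY_R\to\cY_s$, $R\le s\le R'$, with $\Theta_R=\id$. Since $\cY_s\subset\cY_R$, the homeomorphism $\Theta_{R'}$ followed by the inclusion $\cY_{R'}\subset\cY_R$ is homotopic to the identity. So this inclusion is a homotopy equivalence.

Fix $R>R_1$. Lemma \ref{frames} gives $r$ with $\cH_r\subset\cY_R$, and Lemma \ref{wide} gives $R'>R$ with $\cY_{R'}\subset\cH_r$. Apply Proposition \ref{stretch} and the two-out-of-six property to
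\[
\cY_{R'}\subset\cH_r\subset\cY_R\subset\cH.
\]
It follows that $\cY_R\subset\cH$ is a weak homotopy equivalence. The first space has the homotopy type of a finite complex, and the second is a manifold. Whitehead's theorem completes the proof.
\end{proof}

\subsection{Polar parts and the model spaces}
For the rest of the paper, all $p_i$ equal $1$ and $\theta_i\ne\pm\theta_j$ for $i\ne j$. We fix a weighted tree $T$. Since $\Gamma$ contains no fixed point, $T(x)$ is locally constant on $\cH$. Let $\cX$ be the quotient of $\{x:T(x)=T\}$ by $\PSL$, and let $\cX_r\subset\cX$ be defined by $W>r$. The equivariant map $x\mapsto M_1(x)$ identifies $\{x:T(x)=T\}$ with $\PSL\times\cX$. So $\cX$ has the homotopy type of a CW complex, and by Proposition \ref{stretch} each inclusion $\cX_r\subset\cX$ is a weak homotopy equivalence.

We will cut a map into one piece for each vertex, as Shishikura's surgery does. To do so continuously, we use the form $dz/(z-f(z))$ from the holomorphic index formula \cite[\S12]{Mil06} in place of quasiconformal maps.

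A {\em polar part} $\fp$ is a finite collection of principal parts of meromorphic $1$-forms at points of $\EC$. Its {\em order} and {\em residue} are the sums of the orders and of the residues at these points. We write $[a]$ for a simple pole at $a$ with residue $1$. If $\fp$ has residue $0$, then $\omega(\fp)$ denotes the unique form on $\EC$ with polar part $\fp$. In a coordinate in which the poles are finite, polar parts of order $n$ correspond to elements of $\Rat_n^*$, and this defines their topology. For a rational map $f\ne\id$, define $\fp(f)$ by
\begin{equation}\label{form}
\omega(\fp(f)-[\infty])=\frac{dz}{z-f(z)}.
\end{equation}

\begin{lem}\label{polar}
The polar part $\fp(f)$ does not depend on the M\"obius coordinate $z$, and its order at each point is the fixed point multiplicity. The map $f\mapsto\fp(f)$ is a homeomorphism from $\Rat_d$ onto the space of polar parts of order $d+1$ and residue $1$.
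\end{lem}

\begin{proof}
The right side of \eqref{form} is unchanged by affine changes of coordinate. Passing to the coordinate $1/z$ subtracts $dz/z=\omega([0]-[\infty])$ from it. This gives the independence, and the statement on orders is clear at finite points. Conversely, for a polar part of order $d+1$ and residue $1$, equation \eqref{form} defines a rational map with $d+1$ fixed points, hence of degree $d$. Both directions are visibly continuous in a coordinate in which $\infty$ is not fixed.
\end{proof}

Let $I_v$ be the set of edges at a vertex $v$. For $i\in I_v$ and small $\tau\in\C^k$, put
\[
\iota_{i,v}(\tau)=\frac1{1-E(\pm(\theta_i+\tau_i))},\qquad c_v(\tau)=1-\sum_{i\in I_v}\iota_{i,v}(\tau),
\]
with the sign $+$ if $v$ is the outer end of $i$ and $-$ otherwise. The values of $\iota$ at the two ends of an edge add up to $1$. Counting vertices and edges, we obtain
\begin{equation}\label{sums}
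\sum_uc_u(\tau)=1,\qquad\sum_{u\text{ beyond }i}c_u(\tau)=\iota_{i,v}(\tau),
\end{equation}
where ``beyond $i$'' means separated from $v$ by the edge $i$.

Since $\re\iota_{i,v}(0)=1/2$, the equation $c_v(0)=0$ would force $I_v=\{i,j\}$ with $\theta_i=\pm\theta_j$. So there is $0<\varepsilon_1<\varepsilon_0/2$ such that all $c_v$ are holomorphic and nonzero on the closed polydisk $\Delta=\{\max|\tau_i|\le\varepsilon_1\}$.

\begin{defi}
For a vertex with $n_v\ge1$, let $\cS_v$ be the space of all $(\fp_v,(N_{i,v})_{i\in I_v})$ modulo $\PSL$. Here $\fp_v$ is a polar part of order $n_v$ and residue $c_v(0)$, and the $N_{i,v}$ are M\"obius maps such that the points $N_{i,v}(0)$ are distinct and are not poles of $\fp_v$. For $R\ge2$, let $\cS_v(R)$ be the subset where
\begin{enumerate}[label=(\roman*)]
\item the disks $N_{i,v}(\{|z|\le R\})$ are pairwise disjoint and contain no pole of $\fp_v$;
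\item in each coordinate $z=N_{i,v}^{-1}$, we have $|\omega(\fp_v-c_v(0)[\infty])/dz|<1/R$ for $|z|\le R$.
\end{enumerate}
We put $\cS=\prod_v\cS_v$ and $\cS(R)=\prod_v\cS_v(R)$.
\end{defi}

\begin{lem}\label{model}
Let $T$ be admissible. Then $\cS$ is a connected manifold homotopy equivalent to $\T^{k-1}\times\prod_vV(n_v,\kappa_v)$, and each inclusion $\cS(R)\subset\cS$ is a weak homotopy equivalence.
\end{lem}

\begin{proof}
Normalize one of the $N_{i,v}$ to be $z\mapsto1/z$. Then $\fp_v$ is the polar part in $\C$ of $c_v(0)(P/Q)\,dz$, for unique coprime monic polynomials of degrees $n_v-1$ and $n_v$. Each remaining $N_{i,v}$ is a M\"obius map fixing $0$ followed by the translation by $N_{i,v}(0)$. The stabilizer of $0$ is homotopy equivalent to a circle. So $\cS_v\simeq V(n_v,\kappa_v)\times\T^{\kappa_v-1}$, and $\sum(\kappa_v-1)=k-1$. The variety $V(n,\kappa)$ is connected, being a nonempty Zariski open subset of an affine space.

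Replacing every $N_{i,v}(z)$ by $N_{i,v}(sz)$, $0<s\le1$, preserves $\cS(R)$. It moves any compact subset of $\cS$ into $\cS(R)$ when $s$ is small. This proves the last assertion.
\end{proof}

\subsection{Cutting and gluing}
We use the following estimate twice. Recall that the $L^2$ norm of a $1$-form does not depend on the coordinate.

\begin{lem}\label{far}
Consider a sequence of round disks $D\supset\{|z|\le R\}$ with $R\to\infty$, points $a\notin D$, and polar parts $\fq$ with bounded residues $c$ and no pole in $D$. If the $L^2$ norm of $\omega(\fq-c[a])$ on $D$ tends to $0$, then $\omega(\fq-c[\infty])\to0$ locally uniformly on $\C$.
\end{lem}

\begin{proof}
The first form tends to $0$ locally uniformly by the mean value inequality. The two forms are equal if $a=\infty$. Otherwise they differ by $c\,dz/(z-a)$, with $|a|>R$.
\end{proof}

\begin{lem}\label{cut}
If $\cX\ne\emptyset$, then $T$ is admissible. Moreover, for large $r$ there is a continuous map $\Cut:\cX_r\to\cS$, and for each $R$ we have $\Cut(\cX_r)\subset\cS(R)$ when $r$ is large enough.
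\end{lem}

\begin{proof}
Every $\cX_r$ is nonempty. All limits below are taken as $W(x)\to\infty$. Put $N_{i,v}=M_i(x)$ at the outer end of $i$, and $N_{i,v}(z)=M_i(x)(1/z)$ at the inner end. In the coordinate $z=N_{i,v}^{-1}$, Lemma \ref{frames} gives
\begin{equation}\label{limit}
\frac{dz}{z-f(z)}\to\iota_{i,v}(0)\frac{dz}z\quad\text{locally uniformly on }\C^*.
\end{equation}
Let $\fq_v$ be the part of $\fp(f)$ in the region $v$, and $\fb_{i,v}$ the part beyond $i$. Integrating \eqref{limit} over $|z|=1$, we see that there is a unique small $\tau=\tau(x)\to0$ such that each $\fb_{i,v}$ has residue $\iota_{i,v}(\tau)$. Then $\fq_v$ has residue $c_v(\tau)\ne0$, so $n_v\ge1$.

Suppose that a leaf has weight $1$. In the coordinate of its neighbor, the leaf is a bounded Jordan domain along whose boundary $z-f(z)$ winds once around $0$. By the argument principle, $f$ has no pole in this domain. As $f$ preserves the boundary, it maps the domain into itself, contrary to Lemma \ref{recognize}. Thus $T$ is admissible.

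We define $\Cut(x)$ by the maps $N_{i,v}$ and the polar parts
\[
\fp_v=\frac{c_v(0)}{c_v(\tau)}\,\fq_v.
\]
These depend continuously on $x$. Fix $R$. By Lemma \ref{frames}, $N_{i,v}(\{|z|\le R\})$ eventually lies in the union of $A_i$ and the part of the sphere beyond $i$. This gives (i).

For (ii), fix $i\in I_v$, use the coordinate $z=N_{i,v}^{-1}$, and write $\iota_j=\iota_{j,v}(\tau)$. We have
\[
\frac{dz}{z-f(z)}=\iota_i\frac{dz}z+\omega(\fb_{i,v}-\iota_i[0])+\omega\big(\fp(f)-\fb_{i,v}-(1-\iota_i)[\infty]\big).
\]
The last two terms, which we call $\omega_i^-$ and $\omega_i^+$, are the two remaining parts of the Laurent expansion. By \eqref{limit}, $\omega_i^-\to0$ in $L^2$ on $\{|z|>1\}$, and $\omega_i^+\to0$ locally uniformly on $\C$. Now
\[
\omega(\fq_v-c_v(\tau)[\infty])=\omega_i^+-\sum_{j\in I_v\setminus\{i\}}\omega(\fb_{j,v}-\iota_j[\infty]).
\]
Each term of the sum tends to $0$ by Lemma \ref{far}. Indeed, take $D=\EC\setminus N_{j,v}(\overline\D)$ and $a=N_{j,v}(0)$, and use (i) together with the estimate for $\omega_j^-$. This gives (ii).
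\end{proof}

\begin{lem}\label{glue}
Let $T$ be admissible. For large $R$ there is a continuous map $\Glue:\cS(R)\to\cX$, and for each $r$ we have $\Glue(\cS(R))\subset\cX_r$ when $R$ is large enough.
\end{lem}

\begin{proof}
All limits below are taken as $R\to\infty$, uniformly on $\cS(R)$. We proceed in two steps.

\medskip
{\bf Step 1.} We construct a family of rational maps $f_\tau$, $\tau\in\Delta$.

Since $T$ is a tree, we can choose representatives at the vertices so that $N_{i,v'}(z)=N_{i,v}(1/z)$ whenever $i$ has outer end $v$ and inner end $v'$. This choice is unique up to one M\"obius map. Put $M_i=N_{i,v}$ for the outer end $v$. By (i), the annuli $M_i(\{1/R\le|z|\le R\})$ are disjoint and divide the sphere according to $T$, and the poles of $\fp_v$ lie in the region $v$. By \eqref{sums} and Lemma \ref{polar}, there is $f_\tau\in\Rat_d$ with
\[
\fp(f_\tau)=\sum_v\frac{c_v(\tau)}{c_v(0)}\,\fp_v.
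\]

Fix an edge $i$ with outer end $v$, and use the coordinate $z=M_i^{-1}$. For every vertex $u$ on the outer side of $i$, the form $\omega(\fp_u-c_u(0)[\infty])$ tends to $0$ locally uniformly on $\C$. For $u=v$ this is (ii). Otherwise let $j$ be the edge at $u$ leading towards $v$. We apply Lemma \ref{far} with $D=N_{j,u}(\D)$ and $a=N_{j,u}(\infty)$; the $L^2$ norm there is $O(1/R)$ by (ii). Symmetrically, for $u$ on the inner side, $\omega(\fp_u-c_u(0)[0])$ tends to $0$ locally uniformly on $\EC\setminus\{0\}$. Summing and using \eqref{sums}, we obtain
\[
\frac{dz}{z-f_\tau(z)}-\iota_{i,v}(\tau)\frac{dz}z\to0
\]
locally uniformly on $\C^*$, uniformly in $\tau$. Equivalently, the function $u_i=u_{i,\tau}$ given by \eqref{ui} satisfies
\begin{equation}\label{utau}
u_{i,\tau}-\tau_i\to0\quad\text{locally uniformly on }\C/\Z.
\end{equation}

\medskip
{\bf Step 2.} We choose $\tau$.

For large $R$, the map $L(\tau)=(\ell(u_{i,\tau}))_i$ is defined on $\Delta$ and holomorphic in its interior. By \eqref{mean} and \eqref{utau}, $L(\tau)-\tau\to0$ uniformly. By Cauchy's estimate, $\tau\mapsto\tau-L(\tau)$ is then a uniform contraction of $\frac12\Delta$ into itself. So $L$ has a unique zero $\tau^*$ in $\frac12\Delta$. It depends continuously on the point of $\cS(R)$, and $\tau^*\to0$. Put
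\[
f=f_{\tau^*},\qquad h_i=M_i\circ E\circ\Phi_{u_{i,\tau^*}}.
\]
These satisfy \eqref{conj}, and $\Phi_{u_{i,\tau^*}}\to\id$. So the curves $h_i(\T)$ are disjoint and divide the sphere according to $T$, with $n_v$ fixed points in the region $v$.

By Lemma \ref{recognize}, a region missing $J(f)$ would be a leaf of weight $1$ or an annulus of weight $0$. Admissibility excludes both. Hence $(f,h_1,\dots,h_k)$ defines a point of $\cX$, which we take as the value of $\Glue$. Its width tends to $\infty$ by \eqref{utau} and Lemma \ref{wide}.
\end{proof}

\subsection{The components and their homotopy types}

\begin{proof}[Proof of Parts \textup{(c)} and \textup{(d)} of the Main Theorem]
By Lemmas \ref{cut} and \ref{glue}, $\cX$ is nonempty exactly when $T$ is admissible. Assume that it is. We compare $\cX$ and $\cS$ in three steps.

\medskip
{\bf Step 1.} For large $r$, the map $\Glue\circ\Cut:\cX_r\to\cX$ is homotopic to the inclusion.

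Let $x=(f,h_1,\dots,h_k)$ have large width. The family built from $\Cut(x)$ in Lemma \ref{glue} has $M_i=M_i(x)$ and $f_{\tau(x)}=f$, with $\tau(x)\in\frac12\Delta$. By Lemmas \ref{frames} and \ref{unique}, we have $L(\tau(x))=0$ and $h_i=M_i\circ E\circ\Phi_{u_i}(\cdot+t_i)$, where $t_i$ is continuous in $x$ and $|t_i|\le1/8$. So $\tau^*=\tau(x)$, and $\Glue\circ\Cut$ only replaces $h_i$ by $h_i(\cdot-t_i)$. The maps $h_i(\cdot-st_i)$, $0\le s\le1$, give the homotopy.

\medskip
{\bf Step 2.} For large $R$, the map $\Cut\circ\Glue:\cS(R)\to\cS$ is homotopic to the inclusion.

For a glued point $x$, \eqref{sums} gives $\tau(x)=\tau^*$. So $\Cut$ returns the original polar parts $\fp_v$. It replaces $M_i$ by $M_i(x)=M_i\circ m_i$, where $m_i\to\id$ in $\PSL$ as $R\to\infty$, because $\Phi_{u_{i,\tau^*}}\to\id$. Join $m_i$ to the identity by $\exp(s\log m_i)$. Along this path each point $N_{i,v}(0)$ stays in the original disk $N_{i,v}(\D)$. By (i), the path stays in $\cS$.

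\medskip
{\bf Step 3.} The spaces $\cX$ and $\cS$ are homotopy equivalent.

Choose $R_0$, then $r$, then $R$ so large that Steps 1 and 2 apply and we have maps
\[
\cS(R)\xrightarrow{\ \Glue\ }\cX_r\xrightarrow{\ \Cut\ }\cS(R_0)\xrightarrow{\ \Glue\ }\cX.
\]
The composition of the last two is a weak homotopy equivalence by Step 1. So is the composition of the first two, by Step 2 and Lemma \ref{model}. By the two-out-of-six property, $\cS(R_0)\to\cX$ is a weak homotopy equivalence. Lemma \ref{model} and Whitehead's theorem now give Part (d). In particular $\cX$ is connected. Since $\PSL$ is connected, Part (c) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Euclidean division $Q/P=z+b+g(z)$ identifies $V(n,1)$ with $\C\times\Rat^*_{n-1}$. For $k=1$, the admissible trees have weights $a+1$ and $d-a$ with $1\le a\le d-2$. This proves the first statement.

An admissible tree with $m$ leaves satisfies $d+1\ge k+1+m$. For $k=d-2$ it is therefore a path, with weight $2$ at the ends and $1$ elsewhere. There are $2^kk!/2$ ways to label and orient its edges up to isomorphism. Both $V(2,1)$ and $V(1,2)$ are homotopy equivalent to a circle. So each component is homotopy equivalent to a torus of dimension $(k-1)+(k+1)=2d-4$.
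\end{proof}

\begin{thebibliography}{CCMM91}

\bibitem[AB60]{AB60} L. Ahlfors and L. Bers, \emph{Riemann's mapping theorem for variable metrics}, Ann. of Math. \textbf{72} (1960), 385--404.

\bibitem[BH88]{BH88} B. Branner and J. H. Hubbard, \emph{The iteration of cubic polynomials, Part I}, Acta Math. \textbf{160} (1988), 143--206.

\bibitem[BFGH05]{BFGH05} X. Buff, N. Fagella, L. Geyer and C. Henriksen, \emph{Herman rings and Arnold disks}, J. London Math. Soc. (2) \textbf{72} (2005), 689--716.

\bibitem[CGN25]{CGN25} G. Chakraborty, S. Ghora and T. Nayak, \emph{Herman rings: structure, dynamics, and open problems}, arXiv:2512.24118.

\bibitem[CCMM91]{CCMM91} F. R. Cohen, R. L. Cohen, B. M. Mann and R. J. Milgram, \emph{The topology of rational functions and divisors of surfaces}, Acta Math. \textbf{166} (1991), 163--221.

\bibitem[Dri86]{Dri86} L. van den Dries, \emph{A generalization of the Tarski--Seidenberg theorem, and some nondefinability results}, Bull. Amer. Math. Soc. \textbf{15} (1986), 189--193.

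\bibitem[Dri98]{Dri98} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.

\bibitem[Eps99]{Eps99} A. Epstein, \emph{Infinitesimal Thurston rigidity and the Fatou--Shishikura inequality}, Stony Brook IMS preprint, 1999.

\bibitem[FG03]{FG03} N. Fagella and L. Geyer, \emph{Surgery on Herman rings of the complex standard family}, Ergodic Theory Dynam. Systems \textbf{23} (2003), 493--508.

\bibitem[GY22]{GY22} N. Goncharuk and M. Yampolsky, \emph{Analytic linearization of conformal maps of the annulus}, Adv. Math. \textbf{409} (2022).

\bibitem[Han51]{Han51} O. Hanner, \emph{Some theorems on absolute neighborhood retracts}, Ark. Mat. \textbf{1} (1951), 389--408.

\bibitem[Lim23]{Lim23} W. R. Lim, \emph{A priori bounds and degeneration of Herman rings with bounded type rotation number}, arXiv:2302.07794.

\bibitem[Ma\~n85]{Man85} R. Ma\~n\'e, \emph{On the instability of Herman rings}, Invent. Math. \textbf{81} (1985), 459--471.

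\bibitem[MS03]{MS03} S. Marmi and D. Sauzin, \emph{Quasianalytic monogenic solutions of a cohomological equation}, Mem. Amer. Math. Soc. \textbf{164} (2003); numbering as in arXiv:math/0101149.

\bibitem[Mil06]{Mil06} J. Milnor, \emph{Dynamics in one complex variable}, 3rd ed., Princeton University Press, 2006.

\bibitem[Ris99]{Ris99} E. Risler, \emph{Lin\'earisation des perturbations holomorphes des rotations et applications}, M\'em. Soc. Math. Fr. \textbf{77} (1999).

\bibitem[Seg79]{Seg79} G. Segal, \emph{The topology of spaces of rational functions}, Acta Math. \textbf{143} (1979), 39--72.

\bibitem[Shi87]{Shi87} M. Shishikura, \emph{On the quasiconformal surgery of rational functions}, Ann. Sci. \'Ecole Norm. Sup. \textbf{20} (1987), 1--29.

\bibitem[Shi89]{Shi89} M. Shishikura, \emph{Trees associated with the configuration of Herman rings}, Ergodic Theory Dynam. Systems \textbf{9} (1989), 543--560.

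\bibitem[WY16]{WY16} X. Wang and Y. Yin, \emph{Global topology of hyperbolic components I: Cantor circle case}, arXiv:1603.09309.

\bibitem[Yan20]{Yan20} F. Yang, \emph{On the formulas of meromorphic functions with periodic Herman rings}, arXiv:2011.10935.

\end{thebibliography}

\end{document}
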